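\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\la{\lambda}
\def\ka{\kappa}
\def\eps{\varepsilon}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[The Lax--Wendroff scheme through weak shocks]{Convergence through weak shocks for the Lax--Wendroff scheme and other dissipative schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lax--Wendroff scheme, with no limiter and no artificial viscosity, for a scalar conservation law with convex flux. For bounded data close to a non-sonic state we prove that the numerical solutions stay bounded and converge to the entropy solution at all times. The $L^2$ rate is as close as we wish to the optimal value $1/2$. Large non-sonic data are allowed as long as the shocks remain weak. The same holds for every smooth conservative scheme that is dissipative of order $2r$ and accurate of order $r$. The proof corrects the cubic terms of a weighted energy by null terms and then absorbs them.
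\end{abstract}

\maketitle

{\textit{Mathematics Subject Classification 2020}:} 65M12, 65M06, 65M15, 35L65.

{\textit{Key words}:} Lax--Wendroff scheme, dissipative schemes, entropy solutions, nonlinear stability

\section{Introduction}

This paper concerns the approximation of the entropy solution of
\begin{equation}\label{law}
\left\{
\begin{array}{ll}
v_t+f(v)_x=0,& t>0,\ x\in\rr,\\[6pt]
v(0)=v_0\in L^\infty(\rr),
\end{array}
\right.
\end{equation}
by an explicit conservative scheme
\begin{equation}\label{scheme}
u^{n+1}_j=u^n_j-\la(F^n_j-F^n_{j-1})=:H(u^n_{j-s},\dots,u^n_{j+s}),\qquad F^n_j=F(u^n_{j-s+1},\dots,u^n_{j+s}).
\end{equation}
The functions $f$ and $F$ are smooth and $F(p,\dots,p)=f(p)$. The mesh size is $h$ and the time step is $\la h$, with $\la$ fixed. We take for $u^0_j$ the mean of $v_0$ on the cell $((j-1)h,jh]$, and we set $u_h(t,x)=u^n_j$ for $x$ in this cell and $n\la h\le t<(n+1)\la h$. Our main example is the Lax--Wendroff scheme \cite{LW},
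\begin{equation}\label{lw}
F(a,b)=\frac{f(a)+f(b)}2-\frac\la2 f'\Big(\frac{a+b}2\Big)\big(f(b)-f(a)\big).
\end{equation}

Let $g(p,\xi)=\sum_{|k|\le s}\partial_kH(p,\dots,p)e^{ik\xi}$ be the amplification factor at the constant state $p$. We assume that there are an open interval $\cO$ and an integer $r\ge1$ with the following properties.
\begin{itemize}
\item[(H1)] $f''\ne0$ on $\cO$.
\item[(H2)] The scheme is dissipative \cite{Kreiss} of exact order $2r$: for $p\in\cO$,
\[
1-|g(p,\xi)|^2=|e^{i\xi}-1|^{2r}d(p,\xi),
\]
where $d(p,\cdot)$ is a strictly positive trigonometric polynomial.
\item[(H3)] The scheme is accurate of order at least $r$: every smooth local solution $v$ with values in $\cO$ satisfies
\[
v(t+\la h,x)-H\big(v(t,x-sh),\dots,v(t,x+sh)\big)=O(h^{r+1}),\quad h\to0.
\]
\end{itemize}
Scheme \eqref{lw} is of second order, and with $\alpha=\la f'(p)$ we have
\[
1-|g(p,\xi)|^2=\tfrac14\alpha^2(1-\alpha^2)|e^{i\xi}-1|^4.
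\]
Hence (H2) and (H3) hold with $r=2$ wherever $0<\la|f'|<1$. The same is true for the Richtmyer and MacCormack schemes. For the Beam--Warming scheme $d=\frac14\alpha(1-\alpha)^2(2-\alpha)$, so it is covered when $0<\alpha<2$, $\alpha\neq1$.

The theorem of Lax and Wendroff \cite{LW} says that if $u_h$ converges boundedly almost everywhere, then the limit is a weak solution. It leaves open whether $u_h$ is bounded, whether it converges, and whether the limit is the entropy solution. Convergence to smooth solutions was proved in \cite{Strang}. With shocks there are two classical obstacles. The linear Lax--Wendroff scheme is unstable in the maximum norm \cite{Thomee}, and the nonlinear one has steady states that violate the entropy condition \cite{HHL}.

The usual remedy is to put a nonlinear stabilization in the scheme. In \cite{MO} and \cite{CL} the flux contains a viscous term of size $|b-a|(b-a)$, already suggested in \cite{LW}. It yields entropy estimates and, in \cite{CL}, convergence by compensated compactness. Other convergence theorems for high order methods use limiters \cite{OT,LS} or added damping; see \cite{WS} for a recent one. For the plain scheme \eqref{lw}, the stability of stationary discrete shocks under small localized perturbations is proved in \cite{Smyrlis,CF}. Weak stationary shocks for schemes of odd order are treated in \cite{Michelson}. The preprint \cite{EY}, which we could not consult, concerns piecewise smooth solutions. To our knowledge, neither boundedness nor convergence of \eqref{lw} was known for general data in any $L^\infty$-neighbourhood of a constant.

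In the three statements below we assume (H1)--(H3) and fix a compact interval $\cK\subset\cO$ and an exponent $\theta\in(0,1/2)$. We begin with stability in the maximum norm.

\begin{theorem}\label{bounded}
There are positive constants $\delta_0$ and $C$ such that, if $\bar u\in\cK$ and $\|u^0-\bar u\|_{\ell^\infty}\le\delta_0$, the solution of \eqref{scheme} satisfies
\begin{equation}\label{stab}
\|u^n-\bar u\|_{\ell^\infty}\le C\|u^0-\bar u\|_{\ell^\infty}^{\theta},\quad\forall\, n\ge0.
\end{equation}
\end{theorem}

\begin{theorem}\label{conv}
There are positive constants $\delta_0$ and $C$ such that, if $\bar u\in\cK$ and $\|v_0-\bar u\|_{L^\infty(\rr)}\le\delta_0$, the entropy solution $v$ of \eqref{law} satisfies
\begin{equation}\label{rate}
\|u_h(t)-v(t)\|_{L^2(I)}\le C\,h^{\theta}\,t^{\frac12-\theta}
\end{equation}
for every $h>0$, every $t=n\la h$ with $n\ge1$, and every interval $I$ of length $t$.
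\end{theorem}

The data need no regularity and no decay at infinity. For scheme \eqref{lw} the exponent in \eqref{stab} cannot be one, since linearization would then contradict \cite{Thomee}. The exponent of $h$ in \eqref{rate} cannot exceed $1/2$, because a shock in the middle of a cell already produces an error of order $h^{1/2}$.

Sonic states have to be excluded for \eqref{lw}. Indeed, if $f'(\bar u)=0<f''(\bar u)$, there are $u_-<\bar u<u_+$ arbitrarily close to $\bar u$ with $f(u_-)=f(u_+)$. The step from $u_-$ to $u_+$ is a steady state of the scheme, while the entropy solution is a rarefaction wave (compare \cite{HHL}). Thus, when $f''(\bar u)\ne0$ and $\la|f'(\bar u)|<1$, \emph{the Lax--Wendroff scheme converges to the entropy solution for all data near $\bar u$ if and only if $f'(\bar u)\neq0$.}

Our last result shows that only the shocks, and not the data, need to be small.

\begin{theorem}\label{large}
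There is $\delta_1>0$ with the following property. Let $v_0$ take its values in $\cK$. Assume that for some $T,\rho>0$ and all $t\in[0,T]$ the oscillation of $v(t)$ on every interval of length $\rho$ is at most $\delta_1$. Then, for small $h$, the functions $u_h$ are uniformly bounded on $[0,T]\times\rr$. For every $t_0>0$ and every bounded interval $I$,
\[
\max_{t=n\la h\in[t_0,T]}\|u_h(t)-v(t)\|_{L^2(I)}=O(h^\theta).
\]
Moreover $u_h\to v$ at every point of $(0,T)\times\rr$ where $v$ is continuous.
\end{theorem}

If $v$ is uniformly continuous on $[0,T_0]\times\rr$, the local maximum principle gives the above assumption for some $T>T_0$. So for smooth solutions whose gradient blows up before a jump appears, convergence continues past the formation of the shock.

Let us describe the method. Its starting point is an idea of L.~I.~Ignat and T.~I.~Ignat \cite[Lemma 2.1]{II}, who consider a nonlocal Burgers equation whose convective term is not dissipative. They add to the production of energy terms with zero integral, chosen so that it vanishes on constants to the same order as the diffusion. The diffusion then absorbs it if the solution is small in $L^\infty$. We correct the cubic terms in the same way, with telescoping terms. Two new difficulties appear. The corrected cubic term contains only $r+1$ differences while the dissipation contains $2r$, which is three against four for \eqref{lw}. Also, no maximum principle keeps the solution small.

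We overcome both with the weight $e^{-\ka U}$, where $U$ is the primitive of the numerical solution. This is the weight of the Hopf--Cole transformation \cite{Hopf}. With it the telescoping terms leave a quartic term of good sign, and the cubic term is controlled by the quartic term and the dissipation together. The good sign is the one behind Tartar's argument \cite{Tartar}; it was used together with the primitive in \cite{DOW}. The energy is a relative entropy \cite[Ch.~5]{Dafermos} with respect to a focusing wave. The passage from large to small scales is in the spirit of \cite{AL}.

We do not treat strong shocks, fluxes with inflection points, systems or several space dimensions.

Section \ref{sec.bound} contains the weighted estimates and the proof of Theorem \ref{bounded}. Theorems \ref{conv} and \ref{large} are proved in Section \ref{sec.conv}.

\section{Weighted estimates and the boundedness of the solutions}\label{sec.bound}

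After scaling $t$ and $x$ and replacing $f,F$ by $\la f,\la F$, we have $h=\la=1$. Replacing $v$ by $\pm(v-\bar u)$, we may assume that $\bar u=0$ and $f''(0)>0$. Only values near zero will matter, so we modify $f$ away from zero in such a way that $f''$ lies between two positive constants. All the constants below are uniform in $\bar u\in\cK$.

We define the primitives $U^n$ by
\[
U^n_j-U^n_{j-1}=u^n_j,\qquad U^{n+1}_j=U^n_j-F^n_j,
\]
and extend them to $\rr$ by linear interpolation. Let $f^*$ be the Legendre transform of $f$. For a Lipschitz function $V$ let
\[
S_tV(x)=\min_y\Big\{V(y)+tf^*\Big(\frac{x-y}t\Big)\Big\}.
\]
We use the following classical facts \cite[Sections 3.3, 3.4]{Evans}. The semigroup $S_t$ increases neither uniform distances nor Lipschitz constants, and $|S_tV-V|\le Ct$ if $\Lip V\le1$. The function $v=\partial_xS_tV$ is the entropy solution with datum $V'$. For almost every $x$ it equals $(f^*)'((x-y)/t)$, where $y$ is the minimizer. It satisfies Oleinik's inequality $v_x\le C/t$.

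The proof of Theorem \ref{bounded} takes four steps. The two lemmas of the first step are proved at the end of the section.

\medskip
\textbf{Step I. Correction by null terms.}
Let $E$ be the shift, $(Ew)_i=w_{i+1}$, and $\Delta=E-1$. A \emph{local function} $P(p;w)$ is a smooth function of a small parameter $p$ and of finitely many entries of a sequence $w$. We write $(EP)(p;w)=P(p;Ew)$ and call $P-EP$ a \emph{null term}. The flux and the scheme relative to the state $p$ are the local functions
\[
G=F(p+w_{-s+1},\dots,p+w_s)-f(p),\qquad Q=w_0-G+E^{-1}G.
\]
By $|w|_*$ and $|\Delta w|_*$ we denote the maxima of $|w_i|$ and $|\Delta w_i|$ over a fixed, sufficiently large, range of indices. The symbol $\cC_k$ stands for a finite linear combination, with bounded coefficients, of products
\[
\Delta^{k_1}w_{i_1}\,\Delta^{k_2}w_{i_2}\,\Delta^{k_3}w_{i_3},\qquad k_1+k_2+k_3=k,\quad 0\le k_1,k_2,k_3\le r.
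\]

\begin{lemma}\label{identities}
There are a linear form $L$, quadratic forms $D$, $J_2$ and cubic forms $J_3$, $K$, all local and smooth in $p$, such that $D\ge c|\Delta^rw_0|^2$ and, with $J=J_2+J_3$, for small $p$ and $w$,
\begin{align}
Q^2-w_0^2&=-D+J-EJ+\cC_{r+1}+O(|w|_*^3|\Delta w|_*),\label{id1}\\
GQ^2-w_0J&=-\tfrac16f''(p)w_0^4+K-EK+\cC_r+O(|w|_*^3|\Delta w|_*+|w|_*^5),\label{id2}\\
G&=f'(p)w_0+L-EL+\tfrac12f''(p)w_0^2+O(|w|_*|\Delta w|_*+|w|_*^3).\label{id3}
\end{align}
\end{lemma}

Now let $0<\ka\le1$, let $A>0$ be small, and consider a sequence $w$ and a positive summable weight $\omega$ such that
\begin{equation}\label{weight}
|w_j|\le5A,\qquad \omega_{j-1}=e^{\ka w_j}\omega_j,\qquad j\in\zz.
\end{equation}
We write $\av{P}=\sum_j\omega_jP(E^jw)$, $\|z\|_q^q=\sum_j\omega_j|z_j|^q$ and
\[
Z=\sum_j\omega_j,\quad Y=\|w\|_2^2,\quad X_0=\|w\|_4^4,\quad X_r=\|\Delta^rw\|_2^2,\quad X=X_0+X_r.
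\]
The notation $\|\cdot\|_\infty$ is kept for the unweighted uniform norm. By \eqref{weight}, each fixed shift is bounded in the weighted norms, and its norm is at most two when $A$ is small.

\begin{lemma}\label{interp}
Assume \eqref{weight}. For every $\eps>0$ and $A\le A_\eps$, all bounded sequences $z$ satisfy
\begin{equation}\label{int1}
\|\Delta z\|_q\le\eps\|z\|_q+C_\eps\|\Delta^rz\|_q,\qquad 2\le q\le4.
\end{equation}
Moreover,
\begin{gather}
\av{|\cC_r|}\le C(X_0X_r)^{1/2}+o(1)X,\label{int2}\\
\av{|\cC_{r+1}|+|w|_*^3|\Delta w|_*+|w|_*^5}\le o(1)X,\label{int3}
\end{gather}
where $o(1)\to0$ as $A\to0$. All these bounds are uniform in $\ka$, $w$ and $\omega$.
\end{lemma}

\textbf{Step II. The weighted energy.}
From now on $c,C$ do not depend on $\ka$ and $A$, while $c_*,C_*$ and the constants in $O_*$ may depend on them.

We fix a smooth convex function $\Phi$ that equals $f^*$ on $\{|(f^*)'|\le3A\}$, satisfies $|\Phi'|\le4A$, and has a compactly supported second derivative. Given a point $(t_*,x_*)$, which we call the \emph{focus}, we set
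\[
\tau=t_*-t,\qquad \varphi(t,x)=-\tau\,\Phi\Big(\frac{x_*-x}\tau\Big),\qquad p=\varphi_x .
\]
The function $p$ is nonincreasing in $x$ and its derivatives of order $k$ are $O_*(\tau^{-k})$. Where $|p|<3A$ we have $\varphi_t+f(p)=0$. If $|p(t,x)|\le A$, then for all $y\in\rr$
\begin{equation}\label{growth}
c_*m_\tau(y)\le\varphi(t,x)+p(t,x)y-\varphi(t,x+y)\le C_*\frac{y^2}\tau,\qquad m_\tau(y)=\min\Big\{\frac{y^2}\tau,|y|\Big\}.
\end{equation}

Suppose that $\|u^n\|_\infty\le A$ and define
\[
p^n_j=\varphi(n,j)-\varphi(n,j-1),\qquad w^n_j=u^n_j-p^n_j,\qquad \omega^n_j=e^{-\ka(U^n_j-\varphi(n,j))}.
\]
Then \eqref{weight} holds. Where $p^n_j\le-2A$ we have $w^n_j\ge A$, and where $p^n_j\ge2A$ we have $w^n_j\le-A$. On these two half-lines the weight therefore decreases outwards by a factor $e^{-\ka A}$ or better at each site. In particular it is summable. We denote by $Y^n$ and $Z^n$ the corresponding sums. In $\av{P}$, the parameter of $P$ at site $j$ is taken to be $p^n_j$.

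\begin{lemma}\label{main}
There is $\ka_0>0$ such that for every $\ka\in(0,\ka_0]$ one can find $A(\ka)>0$ with the following property. For $A\le A(\ka)$ there are $\tau_0\ge2$ and $C_*$ such that, if $\|u^k\|_\infty\le A$ for $m\le k\le n$ and $t_*-n\ge\tau_0$, then
\begin{gather}
\big|\log Z^n-\log Z^m\big|\le C_*\log(t_*-m),\label{mass}\\
\frac{Y^n}{Z^n}\le C_*\Big(\frac1{t_*-n}+\min\Big\{\frac1{n-m},\frac{Y^m}{Z^m}\Big\}\Big).\label{riccati}
\end{gather}
The constants do not depend on the focus.
\end{lemma}

\begin{proof}
We study the passage from time $k$ to time $k+1$. We omit the index $k$, mark the quantities at time $k+1$ by a prime, and put $\tau=t_*-k$.

Call $j$ central if $|p(k,j)|\le5A/2$. On each side there are at least $c_*\tau$ sites with $2A\le|p|\le5A/2$, so the non-central sites have total weight at most $C_*e^{-c_*\tau}Z$. Since $\omega_j'\le C_*\omega_j$, they contribute $O_*(Z/\tau^2)$ to all the sums below.

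If $\tau_0$ is large, $\varphi_t+f(p)=0$ on the stencil of every central site. There, consistency and Taylor's formula give
\[
H(p_{j-s},\dots,p_{j+s})=p_j'+O_*(\tau^{-2}),\qquad \varphi(k+1,j)-\varphi(k,j)=-f(p_j)+O_*(\tau^{-1}).
\]
Also $p_{j+i}=p_j+O_*(\tau^{-1})$ on the stencil. With the local functions evaluated at $(p_j;E^jw)$, it follows that
\[
w_j'=Q+O_*\big(|w|_*\tau^{-1}+\tau^{-2}\big),\qquad \omega_j'=\omega_je^{\ka G}\big(1+O_*(\tau^{-1})\big).
\]
We expand the exponential and sum over $j$:
\begin{align}
Y'-Y&=\av{Q^2-w_0^2+\ka GQ^2}+O(\ka^2X_0)+O_*(Y/\tau+Z/\tau^2),\label{dy}\\
Z'-Z&=\ka\av{G}+O(\ka^2Y)+O_*(Z/\tau).\label{dz}
\end{align}
For a local form $P$ of degree $l\ge0$, summation by parts and \eqref{weight} give
\begin{equation}\label{null}
\av{P-EP}=\av{(1-e^{\ka w_0})P}+O_*\big(\av{|w_0|^l}/\tau\big).
\end{equation}
The last term comes from the variation of $p_j$.

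We insert \eqref{id1} in \eqref{dy} and apply \eqref{null} to $J_2$ and $J_3$. The terms of first order in $\ka$ add up to $\ka\av{GQ^2-w_0J}$. For this expression we use \eqref{id2}, and \eqref{null} with $P=K$. By Lemma \ref{interp},
\[
Y'-Y\le-cX_r-c\ka X_0+C\ka(X_0X_r)^{1/2}+C\ka^2X_0+o(1)X+C_*\Big(\frac Y\tau+\frac Z{\tau^2}\Big).
\]
We have $C\ka(X_0X_r)^{1/2}\le cX_r/4+C\ka^2X_0$ and $Y\le(X_0Z)^{1/2}$. Choosing first $\ka_0$ and then $A(\ka)$ small, we arrive at
\begin{equation}\label{energy}
Y'-Y\le-c(X_r+\ka X_0)+C_*Z/\tau^2.
\end{equation}

Next we insert \eqref{id3} in \eqref{dz}. Formula \eqref{null} with $P=f'(p)$, whose left-hand side is zero, and with $P=L$ shows that
\[
\ka\av{f'(p)w_0+L-EL}=O(\ka^2Y)+O_*(Z/\tau).
\]
Hence
\[
Z'-Z=\tfrac\ka2\av{f''(p)w_0^2}+O\big(\ka^2Y+\ka AY+\ka Y^{1/2}\|\Delta w\|_2\big)+O_*(Z/\tau).
\]
We use $f''\ge c$ and \eqref{int1} with a small fixed $\eps$. For small $\ka_0$ and $A$ this gives
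\begin{equation}\label{twosided}
-C\ka X_r-C_*Z/\tau\le Z'-Z\le CY+C_*Z/\tau .
\end{equation}

Set $\Lambda=Z-Y$ and $\Gamma=Y+Z/\tau$. As $A$ is small, $Z/2\le\Lambda\le Z$ and $Z/\tau\le\Gamma\le Z$. After a last reduction of $\ka_0$, estimates \eqref{energy} and \eqref{twosided} imply
\[
\Lambda'\ge(1-C_*/\tau)\Lambda,\qquad \Gamma'\le(1+C_*/\tau)\Gamma.
\]
We take $\tau_0\ge2C_*$ and iterate these two inequalities. This proves \eqref{mass}.

Finally let $y=Y/\Lambda\in[0,1]$ and $\sigma=t_*-n$. From \eqref{energy} and $X_0\ge Y^2/Z$ we get
\[
y'\le(1+C_*/\tau)\big(y-c\ka y^2+C_*\tau^{-2}\big)\le y-2\gamma y^2+\gamma B^2\sigma^{-2},
\]
for some positive $\gamma$ and $B$ that depend on $\ka$ and $A$. If $y\ge B/\sigma$, then $y'\le y-\gamma y^2$, and so $1/y'\ge1/y+\gamma$. If $y\le B/\sigma$, then $y'\le(B+\gamma B^2)/\sigma$. Therefore either $y^n\le(B+\gamma B^2)/\sigma$, or $1/y^n\ge1/y^m+\gamma(n-m)$. This is \eqref{riccati}.
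\end{proof}

\textbf{Step III. Control of the primitive.}
In this step $\ka=\ka_0$ and $A=A_0:=A(\ka_0)$. The constants $C_1$ and $C_2$ obtained here are thus fixed once and for all.

\begin{lemma}\label{primitive}
If $\|u^k\|_\infty\le A_0$ for $m\le k\le n$, then
\[
\|U^n-S_{n-m}U^m\|_\infty\le C_1\log(2+n-m).
\]
\end{lemma}

\begin{proof}
Take $t_*=n+\tau_0$ and any $x_*$. Let $k\in\{m,n\}$ and $\tau=t_*-k$. The function $W=U^k-\varphi(k,\cdot)$ is $5A_0$-Lipschitz. Outside the interval $\{|p|\le2A_0\}$, whose length is at most $C\tau$, it increases outwards with slope at least $A_0$. The latter property persists if $\Phi$ is replaced by $f^*$. Thus $\min W=S_\tau U^k(x_*)$ and
\[
c_*e^{-\ka_0\min W}\le Z^k\le C_*\tau e^{-\ka_0\min W}.
\]
By \eqref{mass},
\[
|S_{\tau_0}U^n(x_*)-S_{\tau_0+n-m}U^m(x_*)|\le C_*\log(\tau_0+n-m).
\]
Removing $S_{\tau_0}$ from the two terms changes each of them by at most $C\tau_0$.
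\end{proof}

\begin{lemma}\label{slope}
Let $n\ge1$ and $\|u^k\|_\infty\le A_0$ for $0\le k\le n$. If $\|U^0-V\|_\infty\le b$ and $\Lip V\le\delta$, then for all $i,j\in\zz$
\[
|U^n_i-U^n_j|\le\Big(\delta+C_2\frac{b+\sqrt b}{\sqrt n}\Big)|i-j|+C_2\log(2+|i-j|).
\]
\end{lemma}

\begin{proof}
We first show that any two Lipschitz functions $U$ and $W$ satisfy
\begin{equation}\label{regul}
\Lip(S_tU)\le\Lip W+C\big(\|U-W\|_\infty/t\big)^{1/2}.
\end{equation}
Let $y$ be a minimizer for $S_tU(x)$ and $a=(f^*)'((x-y)/t)$. Comparing $y$ with $y+z$ we find
\[
az\le|z|\Lip W+2\|U-W\|_\infty+Cz^2/t,\quad\forall\,z\in\rr.
\]
Optimizing in $z$ gives \eqref{regul}.

Put $R=|i-j|\ge1$. If $R^2>n$, we use that $U^n$ is within $b+C_1\log(2+n)$ of the $\delta$-Lipschitz function $S_nV$, and that $b\le bR/\sqrt n$.

Assume now that $R^2\le n$. Define $k_l=2^lR^2$, $n_0=n$ and $n_{l+1}=n_l-k_l$. Let $l_*$ be the last index with $n_{l_*+1}\ge0$, so that $n_{l_*+1}<2k_{l_*}$ and $n<4k_{l_*}$. For $l\le l_*$ set $V_l=S_{k_l}U^{n_{l+1}}$. Lemma \ref{primitive} gives $\|U^{n_l}-V_l\|_\infty\le C_1\log(2+k_l)$. Hence, by \eqref{regul},
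\[
\Lip V_l\le\Lip V_{l+1}+C\big(\log(2+k_l)/k_l\big)^{1/2},\qquad l<l_*.
\]
For the last index we apply \eqref{regul} with $W=S_{n_{l_*+1}}V$:
\[
\Lip V_{l_*}\le\delta+C(b/n)^{1/2}+C\big(\log(2+k_{l_*})/k_{l_*}\big)^{1/2}.
\]
Summing these inequalities, $\Lip V_0\le\delta+C(b/n)^{1/2}+CR^{-1}\log(2+R)$. Since $\|U^n-V_0\|_\infty\le C_1\log(2+R^2)$, the lemma follows.
\end{proof}

\textbf{Step IV. Control of the maximum norm.}
We use Lemma \ref{main} a second time, with a flatter weight. For the rest of the paper we fix
\begin{equation}\label{choice}
\ka=\min\Big\{\ka_0,\frac{1-2\theta}{8C_1+C_2}\Big\},\qquad A=\min\{A_0,A(\ka)\},
\end{equation}
and all constants may depend on these values.

\begin{lemma}\label{pointwise}
There are $\delta_*>0$ and $C_3\ge1$ with the following property. Let $0<\delta\le\delta_*$, $n\ge1$ and $\|u^k\|_\infty\le A$ for $0\le k\le n$. Assume that either
\begin{itemize}
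\item[(a)] $\|u^0\|_\infty\le\delta$, or
\item[(b)] $\|U^0-V\|_\infty\le b$, where $\Lip V\le\delta$ and $n\ge(1+b)^2\delta^{-2}$.
\end{itemize}
Then $\|u^n\|_\infty\le C_3\delta^\theta$.
\end{lemma}

\begin{proof}
Fix $j$ and let $\tau=\lceil\delta^{-2}\rceil$, which exceeds $\tau_0$ if $\delta_*$ is small. We take the focus $(n+\tau,j+\tau f'(0))$, so that $p(n,j)=0$. We will use the elementary inequality
\begin{equation}\label{elem}
m_\tau(y)\ge B|y|/\sqrt\tau-B^2,\qquad 0\le B\le\sqrt\tau,
\end{equation}
with a large fixed $B$.

We claim that $Y^n\le CZ^n/\tau$. If $n\ge\tau$, this is \eqref{riccati} with $m=0$. If $n<\tau$, we are in case (a) and $\tau\le t_*\le2\tau$. Let $x_0$ be the zero of $p(0,\cdot)$ and $y=i-x_0$. We divide the weight by $e^{-\ka(U^0(x_0)-\varphi(0,x_0))}$. Since $\Lip U^0\le\delta$, estimates \eqref{growth} and \eqref{elem} give $\omega^0_i\le Ce^{-|y|/\sqrt\tau}$ for all $i$, and $\omega^0_i\ge c$ for $|y|\le\sqrt\tau$. Also $|w^0_i|\le\delta+C(1+|y|)/\tau$. Thus $Y^0\le CZ^0/\tau$, and the claim follows again from \eqref{riccati}.

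In both cases Lemma \ref{slope} gives $|U^n_{j+y}-U^n_j|\le C\delta|y|+C_2\log(2+|y|)$ for $y\in\zz$. By \eqref{growth} and \eqref{elem},
\[
\frac{Z^n}{\omega^n_j}\le C\sum_{y\in\zz}(2+|y|)^{\ka C_2}e^{-|y|/\sqrt\tau}\le C\tau^{(1+\ka C_2)/2}.
\]
Using \eqref{choice} we obtain
\[
|w^n_j|^2\le\frac{Y^n}{\omega^n_j}\le C\tau^{-(1-\ka C_2)/2}\le C\delta^{2\theta}.
\]
It remains to note that $|u^n_j-w^n_j|=|p^n_j|\le C/\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Since $H(0)=0$, there is $C_4\ge1$ such that $\|u^{n+1}\|_\infty\le C_4\|u^n\|_\infty$ whenever $\|u^n\|_\infty\le A$. Choose $\delta_0\le\delta_*$ with $C_4C_3\delta_0^\theta\le A$, and let $\delta=\|u^0\|_\infty\in(0,\delta_0]$. If $\|u^k\|_\infty\le C_3\delta^\theta$ for all $k<n$, then $\|u^k\|_\infty\le A$ for all $k\le n$. Lemma \ref{pointwise}(a) then gives $\|u^n\|_\infty\le C_3\delta^\theta$, and we conclude by induction. In particular $\|u^n\|_\infty\le A$ for all $n$.
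\end{proof}

We now return to the two lemmas of Step I.

\begin{proof}[Proof of Lemma \ref{identities}]
A form of positive degree whose shifts add up to zero on every finitely supported sequence is a null term. Indeed, in each class of monomials that are shifts of one another, the coefficients then add up to zero.

We claim the following. Let $P$ be a cubic form and $k\in\{r,r+1\}$. If
\begin{equation}\label{test}
\int_\rr P\big((\psi(x+ih))_{i\in\zz}\big)dx=O(h^k)\quad\text{as }h\to0,\quad\forall\,\psi\in C_c^\infty(\rr),
\end{equation}
then $P=\cC_k$ up to a null term. In this proof $h$ is an auxiliary parameter.

Let $\sigma(\xi_1,\xi_2,\xi_3)$ be the symmetric symbol of $P$, restricted to the plane $\xi_1+\xi_2+\xi_3=0$. The integral in \eqref{test} is a fixed multiple of $\int\sigma(h\xi)\hat\psi(\xi_1)\hat\psi(\xi_2)\hat\psi(\xi_3)$, taken over this plane. By polarization the same bound holds with three different test functions. Therefore all the Taylor terms of $\sigma$ of degree less than $k$ vanish.

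Put $z_l=e^{i\xi_l}$. Then $\sigma$ is a Laurent polynomial in $z_1,z_2$ that belongs to the ideal generated by $(z_1-1)^{k_1}(z_2-1)^{k_2}$, $k_1+k_2=k$. If $k_1=r+1$, we rewrite one factor by means of
\[
z_1-1=-z_1z_3(z_2-1)-z_1(z_3-1),
\]
and we proceed similarly if $k_2=r+1$. Thus $\sigma$ agrees on the plane with a symbol of some $\cC_k$. The shifts of $P-\cC_k$ add up to zero, and the claim is proved. All these decompositions take place in finite dimensional spaces and can be chosen linear in $P$. Hence they preserve smooth dependence on $p$.

\emph{Proof of \eqref{id1}.} Choose $c>0$ with $d\ge2c$ for small $p$. By the Fej\'er--Riesz theorem, $d(p,\xi)-c=|R_p(e^{i\xi})|^2$, where $R_p$ is the real polynomial, of bounded degree, given in the unit disc by
\[
R_p(z)=\exp\Big(\frac1{4\pi}\int_{-\pi}^\pi\frac{e^{i\xi}+z}{e^{i\xi}-z}\log\big(d(p,\xi)-c\big)d\xi\Big).
\]
Its coefficients are smooth in $p$. We set
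\[
D=c|\Delta^rw_0|^2+|(R_p(E)\Delta^rw)_0|^2.
\]
Let $Q_1$ and $G_1$ be the linear parts of $Q$ and $G$. By (H2) and Parseval's identity, $Q_1^2-w_0^2+D$ is a null term $J_2-EJ_2$.

Let $\psi\in C_c^\infty(\rr)$. For small $\eps$, let $p+v^\eps$ be the smooth solution of the conservation law for $|t|\le1$ with datum $p+\eps\psi$. On the sequence $w_i=\eps\psi(x+ih)$, assumption (H3) gives
\begin{equation}\label{acc}
Q=v^\eps(h,x)+O(h^{r+1}),\qquad Q^2-w_0^2=v^\eps(h,x)^2-v^\eps(0,x)^2+O(h^{r+1}).
\end{equation}
Each remainder is $h^{r+1}$ times a smooth function of $(\eps,h,x)$ with compact support in $x$. We may thus compare the coefficients of the powers of $\eps$. As $\int(v^\eps)^2dx$ is conserved, the cubic part of $Q^2-w_0^2$ satisfies \eqref{test} with $k=r+1$. So it equals $\cC_{r+1}+J_3-EJ_3$.

The function $Q^2-w_0^2$ vanishes on constant sequences. The same is then true for its Taylor remainder of order four, whose gradient is $O(|w|_*^3)$. This remainder is therefore $O(|w|_*^3|\Delta w|_*)$, and \eqref{id1} follows.

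\emph{Proof of \eqref{id2}.} Put $\alpha=f'(p)$. We have $\partial_t(v^\eps)^2=-\partial_xq(v^\eps)$, where
\[
q(a)=\int_0^a2zf'(p+z)dz=\alpha a^2+\tfrac23f''(p)a^3+O(a^4).
\]
We compare the coefficients of $h\eps^2$ and $h\eps^3$ in \eqref{id1} and \eqref{acc}. The terms $D$ and $\cC_{r+1}$ are $O(h^2)$ and do not contribute. We find that on the constant sequence $w\equiv a$
\[
J=\alpha a^2+\tfrac23f''(p)a^3.
\]
On this sequence $Q=a$ and $G=\alpha a+\frac12f''(p)a^2+O(a^3)$. Since $\frac12-\frac23=-\frac16$, the quartic part of $GQ^2-w_0J$ is $-\frac16f''(p)w_0^4+O(|w|_*^3|\Delta w|_*)$.

It remains to check \eqref{test}, with $k=r$, for the cubic part $P=G_1Q_1^2-w_0J_2$. We evaluate all the forms on $w_i=\psi(x+ih)$ and regard them as functions of $x$ with uniformly bounded supports. Let $\Psi(x)=\sum_{i\le0}\psi(x+ih)$, which is $O(1/h)$. The terms of first order in $\eps$ in \eqref{acc} give
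\[
Q_1(x)=\psi(x)-G_1(x)+G_1(x-h)=\psi(x-\alpha h)+O(h^{r+1}).
\]
Summing over the points $x+ih$, $i\le0$, we get $\Psi(x)-G_1(x)=\Psi(x-\alpha h)+O(h^r)$. Consequently
\[
\int_\rr(\Psi-G_1)Q_1^2\,dx-\int_\rr\Psi\psi^2dx=O(h^r).
\]
Since $\Psi(x)-\Psi(x-h)=\psi(x)$, the left-hand side equals
\[
\int_\rr\Psi\,(-D+J_2-EJ_2)\,dx-\int_\rr G_1Q_1^2\,dx=-\int_\rr\Psi D\,dx-\int_\rr P\,dx.
\]
Finally $\Psi D=O(h^{2r-1})$ and $2r-1\ge r$. This proves \eqref{id2}.

\emph{Proof of \eqref{id3}.} On $w\equiv a$ we have $G=f(p+a)-f(p)$. So the coefficients of $G_1$ add up to $f'(p)$, and the quadratic part of $G$ equals $\frac12f''(p)a^2$ on constants.
\end{proof}

\begin{proof}[Proof of Lemma \ref{interp}]
Let $M=m^{-1}(1+E+\dots+E^{m-1})$. We write
\[
\Delta=\Delta M\sum_{i=0}^{r-1}(1-M)^i+\Delta(1-M)^r.
\]
In the first term the absolute values of the coefficients add up to at most $2^{r+1}/m$. The second term is a polynomial in $E$ times $\Delta^r$. We take $m$ large, and then $A$ so small that all the shifts involved have norm at most two. This gives \eqref{int1}.

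For $0\le k\le r$ let $q_k=4r/(r+k)$ and $N_k=\|\Delta^kw\|_{q_k}$. We will prove the weighted Gagliardo--Nirenberg inequality
\begin{equation}\label{gn}
N_k\le CN_0^{1-k/r}(N_r+AN_0^2)^{k/r}\le CX^{1/q_k}.
\end{equation}
Only the case $r\ge2$, $0<k<r$ needs a proof. Put $z=\Delta^{k-1}w$, $q=q_k$ and $\beta(a)=|a|^{q-2}a$. Summation by parts and \eqref{weight} yield
\begin{align*}
N_k^q&=\sum_jz_j\big(\omega_{j-1}\beta(\Delta z_{j-1})-\omega_j\beta(\Delta z_j)\big)\\
&\le C\sum_j\omega_j|z_j|\Big(|\Delta^2z_{j-1}|\big(|\Delta z_{j-1}|+|\Delta z_j|\big)^{q-2}+|w_j||\Delta z_{j-1}|^{q-1}\Big).
\end{align*}
We use $|w_j|\le CA^{1/2}|w_j|^{1/r}$ and H\"older's inequality, noting that $1/q_{k\pm1}=1/q\pm1/(4r)$. With $\eta=A^{1/2}N_0^{1/r}$ we obtain
\[
N_k^2\le CN_{k-1}(N_{k+1}+\eta N_k).
\]
Define $M_0=N_0$ and $M_k=N_k+\eta M_{k-1}$. Then $M_k^2\le CM_{k-1}M_{k+1}$ for $0<k<r$, and hence $M_k\le CM_0^{1-k/r}M_r^{k/r}$. In particular $M_r\le N_r+C\eta N_0^{1/r}M_r^{1-1/r}$. By Young's inequality,
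\[
M_r\le C(N_r+\eta^rN_0)\le C(N_r+AN_0^2),
\]
which proves \eqref{gn}.

If $k_1+k_2+k_3=r$, then $1/q_{k_1}+1/q_{k_2}+1/q_{k_3}=1$. So H\"older's inequality and \eqref{gn} give $\av{|\cC_r|}\le CN_0^2(N_r+AN_0^2)$, which implies \eqref{int2}.

For $1\le k\le r$ and $q=q_{k-1}>2$, we apply \eqref{int1} to $z=\Delta^{k-1}w$ and use that $|\Delta^rw|\le CA$:
\[
\|\Delta^kw\|_q\le\eps N_{k-1}+C_\eps\|\Delta^rw\|_q\le\big(C\eps+C_\eps A^{1-2/q}\big)X^{1/q}.
\]
Thus $\|\Delta^kw\|_{q_{k-1}}\le o(1)X^{1/q_{k-1}}$. In each product of $\cC_{r+1}$ we estimate one differentiated factor in this way and the other two by \eqref{gn}. The case $k=1$ also controls $\av{|w|_*^3|\Delta w|_*}$, and $\av{|w|_*^5}\le CAX_0$. This proves \eqref{int3}.
\end{proof}

\section{Convergence of the solutions}\label{sec.conv}

We keep the unit grid and the choice \eqref{choice}. To estimate the error near a point we use a focusing wave that is tangent there to the entropy solution. The more regular the entropy solution is near that point, the farther away we can put the focus, and the better \eqref{riccati} becomes.

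\begin{proof}[Proof of Theorem \ref{conv}]
Let $2c_1$ be the constant in the lower bound of \eqref{growth}. We decrease the number $\delta_0$ of Theorem \ref{bounded} so that $2\delta_0\le c_1$. Recall that $\|u^k\|_\infty\le A$ for all $k$.

Fix $n\ge1$ and write $v$ for the left-continuous representative of $v(n,\cdot)$, so that $|v|\le\delta_0$. Let $V=S_nV_0$, where $V_0$ is the primitive of $v_0$ that agrees with $U^0$ on $\zz$. Then $V'=v$. By Lemma \ref{primitive} and Oleinik's inequality,
\begin{equation}\label{known}
\|U^n-V\|_\infty\le C_1\log(2+n)+C,\qquad \mu(I)\le C(1+|I|/n)
\end{equation}
for every interval $I$, where $\mu=|v_x|$ is the total variation measure of $v$. Set
\[
e_i=\int_{i-1}^i|u^n_i-v(x)|^2dx.
\]
After scaling, \eqref{rate} follows from
\begin{equation}\label{goal}
\sum_{i\in I}e_i\le Cn^{1-2\theta}\qquad\text{for every interval $I$ of length $n$.}
\end{equation}
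Since $e_i\le C$, we may assume that $n$ is large.

\medskip
\textbf{Step I. The error near a good point.}
For $\tau_0\le\tau\le n$ we say that $j\in\zz$ is \emph{$\tau$-good} if
\[
\mu([j-R,j+R])\le c_1R/\tau,\quad\forall\,R\ge\sqrt\tau,
\]
and \emph{$\tau$-bad} otherwise. We claim that every $\tau$-good point satisfies
\begin{equation}\label{block}
\sum_{|i-j|\le\sqrt\tau}e_i\le Cn^{4\ka C_1}\tau^{-1/2}.
\end{equation}
At such a point $|v(j+y)-v(j)|$ is bounded both by $c_1\max\{|y|,\sqrt\tau\}/\tau$ and by $2\delta_0\le c_1$. Hence
\[
|V(j+y)-V(j)-v(j)y|\le c_1(m_\tau(y)+1).
\]
We take the focus $(n+\tau,j+\tau f'(v(j)))$, so that $p(n,j)=v(j)$. Put $W_i=U^n_i-\varphi(n,i)$ and $\ell=2C_1\log(2+n)$. By \eqref{growth} and \eqref{known},
\[
W_i-W_j\ge c_1m_\tau(i-j)-\ell-C\quad\text{for all }i,\qquad W_i-W_j\le\ell+C\quad\text{for }|i-j|\le\sqrt\tau.
\]
Therefore $Z^n/\omega^n_i\le C\sqrt\tau\,e^{2\ka\ell}$ for $|i-j|\le\sqrt\tau$. Since $\tau\le n$, estimate \eqref{riccati} with $m=0$ gives $Y^n\le CZ^n/\tau$. Thus
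\[
\sum_{|i-j|\le\sqrt\tau}|u^n_i-p^n_i|^2\le Cn^{4\ka C_1}\tau^{-1/2}.
\]
On the cells involved, both $p^n_i$ and $v$ are within $C\tau^{-1/2}$ of $v(j)$. This proves \eqref{block}.

\medskip
\textbf{Step II. Counting the bad points.}
Let $\tau_0\le\tau\le c_2n$, where $c_2$ is a small constant. Each $\tau$-bad point of $I$ is the centre of an interval of radius $R\ge\sqrt\tau$ whose $\mu$-measure exceeds $c_1R/\tau$. By \eqref{known}, $c_1R/\tau\le C(1+R/n)$, and for small $c_2$ this forces $R\le C\tau$. All these intervals thus lie in one interval of length $Cn$, which has $\mu$-measure at most $C$.

By Vitali's lemma there is a disjoint subfamily whose fivefold dilations cover the bad points. Its radii add up to at most $C\tau$, and each of them is at least $\sqrt\tau$. So the $\tau$-bad points of $I$ can be covered by $C\sqrt\tau$ intervals of length $\sqrt\tau$.

\medskip
\textbf{Step III. Summing over the scales.}
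Let $\tau$ run through the numbers $2^l\tau_0\le c_2n$, $l\ge0$, and let $\bar\tau$ be the largest of them. At most $C$ points of $I$ are $\tau_0$-bad, and they contribute at most $C$ to \eqref{goal}. Every other point is either $\bar\tau$-good, or $\tau$-good and $2\tau$-bad for some $\tau<\bar\tau$.

Each of these classes is covered by $C\sqrt\tau$ intervals of length $\sqrt\tau$, where $\tau$ is its own scale. For the first class this holds because $\bar\tau$ is comparable to $n$, and for the others it follows from Step II. We keep only the intervals that meet the class, so that each contains a $\tau$-good point. By \eqref{block}, each class contributes at most $Cn^{4\ka C_1}$. Hence
\[
\sum_{i\in I}e_i\le Cn^{4\ka C_1}\log n.
\]
By \eqref{choice} we have $4\ka C_1\le(1-2\theta)/2$, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $\delta_0$ be as in the previous proof. We choose $\delta_1\le\delta_*$ such that $C_3\delta_1^\theta+\delta_1\le\delta_0/2$. We still work on the unit grid, where the length $\rho$ becomes $R=\rho/h$ and the final time becomes $T/(\la h)$, but we no longer normalize $\bar u$. Sequences are identified with piecewise constant functions. Let $V$ be defined by $V_x=v$, $V_t=-f(v)$ and $V(0)=U^0$ on $\zz$.

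\medskip
\textbf{Step I. Localization.}
Suppose that at some time $m\le T/(\la h)$ we have
\begin{equation}\label{induction}
\|u^m-v(m)\|_\infty\le\delta_0/2,\qquad\|U^m-V(m)\|_\infty\le M\log(1/h),
\end{equation}
with $M$ independent of $h$. This is true for $m=0$.

Let $I$ be an interval with integer endpoints and length between $R/2$ and $R$. Let $\bar u\in\cK$ be the mean of $v(m)$ on $I$. We replace $u^m$ and $v(m)$ by $\bar u$ outside $I$, and extend their primitives from $I$ with slope $\bar u$. We mark with a tilde the discrete and the exact evolutions of these new data.

Let $N=\lfloor cR\rfloor$, with $c$ small. The scheme and the equation have finite speed of propagation. So for $m\le n\le m+2N$ the new solutions and their primitives coincide with the old ones on the middle half of $I$.

We have $\|\tilde v-\bar u\|_\infty\le\delta_1$ and $\|\tilde u^m-\bar u\|_\infty\le\delta_0$. By the proof of Theorem \ref{bounded}, $\|\tilde u^n-\bar u\|_\infty\le A$ for all $n\ge m$. For small $h$, Lemma \ref{primitive} gives
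\[
\|\tilde U^n-\tilde V(n)\|_\infty\le(M+2C_1)\log(1/h),\qquad m\le n\le m+2N.
\]
We also apply Lemma \ref{pointwise}(b), with $\delta=\delta_1$ and $b=M\log(1/h)$. For small $h$ it gives
\[
\|\tilde u^n-\tilde v(n)\|_\infty\le C_3\delta_1^\theta+\delta_1\le\delta_0/2,\qquad n\ge m+\sqrt N.
\]
As $I$ is arbitrary, \eqref{induction} holds at all times in $[m+\sqrt N,m+2N]$, with $M+2C_1$ in place of $M$.

We apply this argument at $m=0,N,2N,\dots$. The number of steps is bounded independently of $h$. Hence $u_h$ is uniformly bounded, and \eqref{induction} holds with a single constant $M$ for all $m\in[\sqrt N,T/(\la h)]$.

\medskip
\textbf{Step II. The error estimate.}
Given $n$ with $t_0\le n\la h\le T$, choose a multiple $m\ge0$ of $N$ such that $\min\{n,N\}\le n-m\le2N$. Then $n-m$ is comparable to $1/h$. We localize at time $m$ as in Step I, and denote by $\hat v$ the entropy solution equal to $\tilde u^m$ at time $m$. By \eqref{goal},
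\[
\int_I|\tilde u^n-\hat v(n)|^2dx\le Ch^{2\theta-1}.
\]
The primitives of $\hat v(n)$ and $\tilde v(n)$ differ by at most $M\log(1/h)$. By Oleinik's inequality, both $\hat v(n)$ and $\tilde v(n)$ have total variation at most $C$ on $I$. An integration by parts gives
\[
\int_I|\hat v(n)-\tilde v(n)|^2dx\le C\log(1/h).
\]
In the original variables these integrals are multiplied by $h$. A fixed bounded interval is covered by a bounded number of middle halves, so the $L^2$ error on it is $O(h^\theta)$.

\medskip
\textbf{Step III. Points of continuity.}
Let $v$ be continuous at a point $(t_1,x_1)$ of $(0,T)\times\rr$, in the original variables. Let $\bar u=v(t_1,x_1)$ and $0<\delta\le\delta_1$. There is a rectangle centred at this point on which $|v-\bar u|\le\delta$.

We repeat the localization of Step I with this $\bar u$ and with the spatial side of the rectangle, shortened to whole cells, in place of $I$. We start from the last grid time before $t_1-\eta$, where $\eta>0$ is small and independent of $h$. Estimate \eqref{induction} holds at that time, and the localization does not change $u_h(t_1,x_1)$. Lemma \ref{pointwise}(b) then gives
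\[
\limsup_{h\to0}|u_h(t_1,x_1)-\bar u|\le C_3\delta^\theta.
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

\end{document}
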